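\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propose}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\An}{A^{\natural}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hyb}{\mathrm{hyb}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ie}{{\it i.e.\/},\ }
\newcommand{\cf}{{\it cf.\/}\ }

\begin{document}

\title[Torsion in vector extensions]{Torsion in vector extensions of degenerating abelian schemes}
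\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the relative Manin--Mumford problem, for subvarieties of any dimension, in vector extensions of a one-parameter family of abelian varieties over $\Qb$ with a totally degenerate fibre. This covers all vector extensions of powers of a complex elliptic scheme. The main step is a height bound for the torsion points on a proper subvariety of the universal vector extension.
\end{abstract}

\maketitle

Let $G\to S$ be a smooth commutative group scheme with connected fibres over a complex variety (varieties are irreducible). Call a closed subvariety $X\subseteq G$ \emph{generating} if it dominates $S$ and no component of its geometric generic fibre lies in a proper algebraic subgroup. Suppose that $X$ is generating and that the points of $X$ which are torsion in their fibres are Zariski dense. The relative Manin--Mumford problem asks whether
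\begin{equation}\label{rmm}
\dim X\geq \dim G-\dim S.
\end{equation}
If $S$ is a point this is Hindry's theorem \cite{Hi}. For abelian schemes it was proved by Gao and Habegger \cite{GH2}, after the work of Masser and Zannier on curves. For semi-abelian schemes it holds outside special subvarieties of Ribet type, by Nguyen-Dang \cite{ND}.

There remain the groups with an additive part, in the first place the \emph{vector extensions}, \ie extensions of an abelian scheme $A$ by a vector bundle. They govern integration in elementary terms. Here the results for families known to us concern curves $X$: see Schmidt \cite{Sc} for extensions of an elliptic scheme by $\G_a$, and Masser--Zannier \cite{MZ} (\cf also \cite{Ga} for a general framework). If $A$ has relative dimension $g$ and $G=\An$ is its universal vector extension, then \eqref{rmm} predicts $\dim X\geq 2g$, while \cite{GH2} gives $\dim X\geq g$. In between, $X$ may dominate $A$, and the usual comparison of the N\'eron--Tate height with the height on the base is no longer available.

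In this note we close the gap when $A$ degenerates. Say that an abelian scheme over a smooth curve $C$ is \emph{totally degenerate} if, after a finite base change, the connected N\'eron model has a torus as its fibre at some point of the completion of $C$.

\subsection*{\bf Theorem}{\em Let $A\to C$ be a totally degenerate abelian scheme of relative dimension $g$ over a smooth curve, both defined over $\Qb$.
\begin{itemize}
\item[(i)] Let $S\to C_{\C}$ be any morphism from a complex variety and let $G\to S$ be any vector extension of $A_S$. Then every generating $X\subseteq G$ with Zariski dense torsion satisfies \eqref{rmm}.
\item[(ii)] Let $X\subsetneq \An$ be generating and defined over a number field $k$. Then the algebraic torsion points $x$ of some dense open subset of $X$ have order $O([k(x):\Q]^{\kappa})$, where $\kappa$ depends only on $g$.
\end{itemize}}
\medskip

Taking for $A$ a power of the Legendre family, we get \eqref{rmm} for all vector extensions of powers of an elliptic scheme, over any complex base. The theorem also applies to Jacobians of one-parameter families of curves having a stable fibre with rational components. The bound is sharp (see \ref{sharp}). We do not prove \eqref{rmm} for vector extensions of arbitrary abelian schemes: our height estimate needs the degenerate fibre.

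The estimate comes from the following observation. Suppose that a torsion point of $\An$ is $v$-adically close to the degenerate fibre. Its position on the tropical torus $\R^g/\Z^g$ is given by a rational vector, and its additive coordinates are $v$-adically close to the \emph{same} rational vector. An equation of $X$ therefore confines the tropical position to a real hypersurface, except at places of small total weight. On the other hand, when the parameter has large height, the tropical positions visit every open set.

The last fact is a variant of Gubler's tropical equidistribution \cite{Gu}, which we prove directly. Bounding heights through the places close to a degenerate fibre is familiar from Andr\'e's $G$-function method and from Daw--Orr \cite{DO}, although we use no $G$-functions. We deduce (i) from (ii) by the strategy of Pila and Zannier \cite{PZ}.

Section 1 contains the height bound and the proof of (ii). Section 2 contains the proof of (i).

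\section{Heights}

\subsection{Setting}\label{setting}
Assume $g\geq1$. For subvarieties of $\An$, the hypotheses and conclusions of the theorem are not affected by an isogeny, by a finite covering of $C$ (we pass to a component of the preimage of $X$), or by shrinking $C$. So we may assume the following. The curve $C$ is affine, and everything is defined over a number field $k\subset\C$. There is a $k$-point $o$ of the completion $\overline C$ at which $A$ has split toric reduction. There is $t\in\cO(C)^{\times}$ with a simple zero at $o$. Put $F=k(C)$ and $K=k((t))$, with $|t|=e^{-1}$ and $|k^\times|=1$. The superscript ``an'' denotes Berkovich analytification over $K$.

Fix $f\in F$ whose only pole is $o$, of order $m_0>0$. Let $v$ be an absolute value of $\Qb$ extending the usual $|\cdot|_p$, where $p\leq\infty$. For $c\in C(\Qb)$ set
$$\ell_v(c)=\frac{1}{m_0}\log^+|f(c)|_v,\qquad h(c)=\sum_v\ell_v(c).$$
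Sums over $v$ are taken over the places of a number field $L\supseteq k$ of definition, with the weights $[L_v:\Q_p]/[L:\Q]$. Thus $h$ is a Weil height attached to the divisor $o$. We write $O_v(1)$ for a quantity bounded by a constant which depends only on $p$ and vanishes for almost all $p$. Implied constants never depend on the points under consideration.

We have the uniformization $A^{\an}=T^{\an}/\{q^{\lambda}:\lambda\in\Z^g\}$, where $T=\G_m^g$ and $q^\lambda\in T(K)$ (see \cite{BL} and \cite[Ch.~6]{FP}). Here $\ord_t q^{\lambda}=Q\lambda$ for an integral matrix $Q$ with $\det Q\neq0$. If $u$ is the coordinate vector of $T$, the formula $r=-Q^{-1}\log|u|$ defines a continuous map
$$r:A^{\an}\to\R^g/\Z^g.$$
Operations on vectors, and bounds on their absolute values, are meant componentwise.

\begin{lemma}\label{unif}{\rm (\cf \cite{Ma})}
The analytification of $\An$ is the quotient of $(T\times\G_a^g)^{\an}$ by the lattice $\{(q^{\lambda},\lambda):\lambda\in\Z^g\}$.
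\end{lemma}
\begin{proof}
The quotient is an extension of $A^{\an}$ by $\G_a^g$, and is algebraic by GAGA. Suppose that its push-out along a linear form $l$ splits. Then $\varphi(q^\lambda u)-\varphi(u)=l(\lambda)$ for some analytic function $\varphi$ on $T^{\an}$, and comparing constant terms gives $l=0$. The classifying map $(K^g)^{\vee}\to H^1(A_K,\cO)$ is thus injective, hence bijective.
\end{proof}

Choose an $F$-rational basis of the vector part of $\An$ which is congruent modulo $t$ to the standard basis in \ref{unif}. After shrinking $C$ it identifies the vector part with $\G_a^g$ over $C$. From now on the coordinates $(u,z)$ on $T\times \G_a^g$ refer to this basis, so that the lattice is
\begin{equation}\label{lattice}
\{(q^{\lambda},M\lambda):\lambda\in\Z^g\},\qquad M\in \mathrm{GL}_g(k[[t]]),\quad M\equiv 1 \bmod t .
\end{equation}

\subsection{Hybrid spaces}
We carry inequalities from $K$ to the places of $\Qb$, archimedean or not, by a compactness argument in the manner of Morgan and Shalen \cite{MS}.

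\begin{defn}
Let $Y$ be a quasi-projective $C$-scheme. Let $Y^{\hyb}$ be the disjoint union of $Y^{\an}$ and of the set of pairs $(y,v)$, where $y\in Y(\Qb)$ lies over a point $c$ with $\ell_v(c)>0$. For a regular function $\varphi$ on an open subscheme $V\subseteq Y$, extend $|\varphi|$ from $V^{\an}$ to $V^{\hyb}$ by
$$|\varphi|(y,v)=|\varphi(y)|_v^{1/\ell_v(c)}.$$
Give $Y^{\hyb}$ the coarsest topology for which all the $V^{\hyb}$ are open and all the $|\varphi|$ are continuous.
\end{defn}

Morphisms over $C$ induce continuous maps. Since $F$ is dense in $K$, the subspace $Y^{\an}$ has its usual topology. Let $Y$ be projective over $C$, with homogeneous coordinates $\phi_j$. Then the topology is also defined by the global functions $\|s\|=|s|/\max_j|\phi_j|^{\deg s}$, where $s$ runs over the forms with coefficients in $\cO(C)$. In particular every point has a basis of closed neighbourhoods.

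\begin{lemma}\label{transfer}
Let $Y$ be projective over $C$ and let $U\subseteq Y^{\hyb}$ be an open set containing $Y^{\an}$. There are constants $R_p\geq0$, almost all zero, such that $(y,v)\in U$ whenever $v\mid p$ and $\ell_v(c)>R_p$.
\end{lemma}
\begin{proof}
Otherwise, for every $n$ there is $(y_n,v_n)\notin U$ such that either $\ell_n=\ell_{v_n}(c_n)$ exceeds $n$, or $v_n$ lies over a finite prime exceeding $n$. Then $|\alpha|_{v_n}^{1/\ell_n}\to1$ for all $\alpha\in\Qb^{\times}$. Since $|f(c_n)|_{v_n}^{1/\ell_n}=e^{m_0}$, no point occurs infinitely often among the $c_n$.

Take limits along a non-principal ultrafilter. The map
$$F\to[0,\infty],\qquad \varphi\mapsto\lim|\varphi(c_n)|_{v_n}^{1/\ell_n}$$
satisfies the ultrametric inequality, because it sends $2$ to $1$. It sends a polynomial in $f$ of degree $j$ to $e^{m_0j}$. As $F$ is algebraic over $k(f)$, it is finite and non-zero on $F^\times$. So it is an absolute value, trivial on $k$, with value $e^{m_0}$ at $f$. It must be the one induced from $K$.

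Some coordinate $\phi_i$ has maximal absolute value at $(y_n,v_n)$ for a set of $n$ in the ultrafilter. The same limit, taken at the $y_n$, is then a multiplicative seminorm on the ring of $\{\phi_i\neq0\}$, compatible with the absolute value of $F$. It defines a point $\xi\in Y^{\an}$ with $\|s\|(y_n,v_n)\to\|s\|(\xi)$ for all $s$. Hence $(y_n,v_n)\to\xi\in U$, a contradiction.
\end{proof}

\subsection{Charts}
We replace the analytic coordinates $(u,z)$ by algebraic ones. Let $\xi\in A^{\an}$. The map $T^{\an}\to A^{\an}$ is a local isomorphism, so near $\xi$ we can choose a branch of $u$. It determines a branch of $z$ on the part of $(\An)^{\an}$ above. This branch differs from an algebraic trivialization of the $\G_a^g$-torsor $\An\to A$ by an analytic function near $\xi$. Now the values at $\xi$ of the rational functions on $A$ regular there are dense in the completed residue field of $\xi$. We can therefore approximate both $u$ and this difference at $\xi$, and hence near $\xi$.

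Since $A^{\an}$ is compact, we get finitely many open sets $U_i\subseteq A^{\hyb}$ covering $A^{\an}$, affine open sets $V_i\subseteq A$ with $\overline{U_i}\subseteq V_i^{\hyb}$, morphisms $u_i:V_i\to T$, and $\G_a^g$-equivariant morphisms $z_i:\An|_{V_i}\to\G_a^g$, with the following property. Every point of $\An$ with values in a complete extension of $K$, and lying over $\overline{U_i}$, has a lift $(u,z)$ such that
\begin{equation}\label{approx}
|u_i/u-1|<e^{-1},\qquad |z_i-z|<e^{-1}.
\end{equation}
Put $r_i=-Q^{-1}\log|u_i|$, a continuous map $V_i^{\hyb}\to\R^g$.

Below, $x\in\An(L)$ denotes a torsion point of order $N$, with images $P\in A(L)$ and $c\in C(L)$, and $d=[L:\Q]$.

\begin{lemma}\label{key}
Let $\varepsilon>0$. There are constants $R_p\geq0$, almost all zero, with the following property. If $v\mid p$, $\ell=\ell_v(c)>R_p$ and $(P,v)\in U_i$, then there is $\rho\in N^{-1}\Z^g$ such that
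\begin{itemize}
\item[(a)] $|r_i(P,v)-\rho|_{\infty}<\varepsilon$;
\item[(b)] $|z_i(x)-\rho|_v\leq e^{-\ell/2}\max(1,|N|_v^{-1})$;
\item[(c)] if $R_p=0$, then $\rho$ has a common denominator $\ll d\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
For indices $i,j,j'$, let $\Omega\subseteq(A\times_CA)^{\hyb}$ be the closed set where $P_1\in\overline{U_i}$, $P_2\in\overline{U_j}$ and $P_1+P_2\in\overline{U_{j'}}$. Consider
$$\mu=\frac{u_i(P_1)\,u_j(P_2)}{u_{j'}(P_1+P_2)},\qquad
\zeta=z_i(x_1)+z_j(x_2)-z_{j'}(x_1+x_2).$$
By equivariance $\zeta$ does not depend on the lifts $x_1,x_2\in\An$ of $P_1,P_2$. So $\mu$ and $\zeta$ are regular on a Zariski open set containing $\Omega$. Let $q_0^{\lambda}\in T(k)\,t^{Q\lambda}$ be the leading term of $q^\lambda$. By \eqref{lattice} and \eqref{approx}, at each analytic point of $\Omega$ there is $\lambda\in\Z^g$ with
\begin{equation}\label{cocycle}
|\mu/q_0^{\lambda}-1|<e^{-1/2},\quad |\zeta-\lambda|<e^{-1/2},\quad
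\bigl|\,Q^{-1}\log|\mu|+\lambda\,\bigr|_\infty<\varepsilon .
\end{equation}
These conditions are open. We apply Lemma~\ref{transfer}, for each triple of indices, to the union of the sets they define with the complement of $\Omega$. We also apply it to $\bigcup U_j$ and to $\{e^{-2}<|t|<1\}$. This gives the $R_p$. We increase them so that $R_p>0$ for $p=\infty$ and for the primes above which some coefficient of some $q_0^\lambda$ is not a unit.

Now let $\ell>R_p$. For $n\in\Z/N$ choose $j_n$ with $(nP,v)\in U_{j_n}$. Let $\mu_n,\zeta_n$ be the values at $(P,nP)$ of the functions attached to $(i,j_n,j_{n+1})$, and let $\lambda_n$ satisfy \eqref{cocycle} there. Telescoping, we get
$$\prod_n\mu_n=u_i(P)^N,\qquad \sum_n\zeta_n=Nz_i(x).$$
Put $\rho=N^{-1}\sum\lambda_n$. The third inequality in \eqref{cocycle} gives (a). The second one reads $|\zeta_n-\lambda_n|_v<e^{-\ell/2}$ and gives (b).

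Let $R_p=0$, and let $\ord_v:L^\times\to\Z$ be the normalized valuation. The first inequality gives $\ord_v\mu_n=\ord_v(t(c))\,Q\lambda_n$. Hence
$$\ord_v(t(c))\,Q\rho=\ord_v u_i(P)\in\Z^g .$$
Since $0<\ord_v t(c)\leq 2d\ell/\log p$, this proves (c).
\end{proof}

\begin{propose}\label{upper}
Let $X\subsetneq\An$ be closed. There is an open set $W\subseteq A^{\hyb}$, containing a fibre of $r$, such that all torsion points $x\in X(\Qb)$ satisfy
$$\sum_{v:\,(P,v)\in W}\ell_v(c)\ll (d\log 2N)^{g+2}.$$
\end{propose}
\begin{proof}
Choose a vector in $\R^g$ whose coordinates are algebraically independent over $\Q$. Above it, the monomials $t^ju^{\chi}$ $(j\in\Z,\ \chi\in\Z^g)$ have pairwise distinct absolute values. So the corresponding fibre of $r$ is a single point $\xi$, at which every non-zero analytic function on $T^{\an}$ has one dominant monomial. Rational functions on $A$ are quotients of such functions. Therefore $\xi$ lies over the generic point of $A$, and every $\varphi\in k(A)$ with $|\varphi|(\xi)\leq1$ satisfies $|\varphi-\alpha|(\xi)<1$ for some $\alpha\in k$.

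Fix $i$ with $\xi\in U_i$. Take a non-zero polynomial $\Phi=\sum\varphi_{\nu}z_i^{\nu}$ with coefficients in $\cO(V_i)$ which vanishes on $X$, and let $D$ be its degree. Divide it by a coefficient of maximal absolute value at $\xi$. The $\varphi_\nu$ are now regular on a dense open set $V\subseteq V_i$. There are $\alpha_\nu\in k$, not all zero, and $0<\delta\leq1/2$ with $|\varphi_\nu-\alpha_\nu|(\xi)<e^{-\delta}$. The polynomial $\Phi_0=\sum\alpha_\nu Z^\nu$ does not vanish at $r_i(\xi)\in\R^g$, whose coordinates are algebraically independent. Choose $\varepsilon$ so that $\Phi_0$ has no real zero within $2\varepsilon$ of $r_i(\xi)$. Define $W\subseteq U_i\cap V^{\hyb}$ by
$$|\varphi_\nu-\alpha_\nu|<e^{-\delta}\ \text{ for all }\nu,\qquad |r_i-r_i(\xi)|_\infty<\varepsilon .$$

Take the $R_p$ of Lemma~\ref{key}. The places with $\ell_v(c)\leq R_p$ contribute $O(1)$ to the sum. Let $v$ be another place with $(P,v)\in W$, and let $\rho_v$ be given by the lemma. By (a), $\rho_v$ lies in a fixed bounded subset of $\R^g$, and $\Phi_0(\rho_v)$ is a \emph{non-zero} element of $k$. Its height is $\ll\log 2N$. Since $\Phi(x)=0$, we have
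$$\Phi_0(\rho_v)=\bigl(\Phi_0(\rho_v)-\Phi_0(z_i(x))\bigr)-\sum_\nu(\varphi_\nu(P)-\alpha_\nu)\,z_i(x)^\nu .$$
By (b) and the definition of $W$ this yields
\begin{equation}\label{local}
\delta\,\ell_v(c)\leq\log^+|1/\Phi_0(\rho_v)|_v+D\log^+|1/N|_v+O_v(1).
\end{equation}
Liouville's inequality in the fixed field $k$ now gives $\ell_v(c)\ll\log 2N$. So the finitely many $p$ with $R_p>0$ contribute $O(\log 2N)$.

At the remaining places, (c) shows that $\rho_v$ has a denominator $\ll d\log 2N$. Hence $\rho_v$ takes $\ll(d\log 2N)^{g+1}$ values. For each value $\rho$, summing \eqref{local} over the places with $\rho_v=\rho$ bounds their contribution by $O(\log 2N)$.
\end{proof}

\subsection{Construction}
We construct an auxiliary theta function, in order to show that the sum in \ref{upper} accounts for a fixed proportion of $h(c)$.

\begin{propose}\label{lower}
Let $W\subseteq A^{\hyb}$ be an open set containing a fibre $r^{-1}(\rho_0)$. There is a dense open set $A^{\circ}\subseteq A$ whose algebraic torsion points $P$ satisfy
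$$h(c)\ll1+\sum_{v:\,(P,v)\in W}\ell_v(c).$$
\end{propose}
\begin{proof}
Let $\cL=\cL_0\otimes[-1]^*\cL_0$ with $\cL_0$ very ample, and let $\phi=(\phi_j)$ be sections of $\cL$ which embed $A$ in a projective space over $C$. We recall the analytic description of sections (\cite{BL}, \cite[Ch.~6]{FP}). There is an integral matrix $\psi$ such that $\langle\psi\lambda,Q\lambda'\rangle$ is symmetric and positive definite, and the sections of $\cL^m$ over $K$ are the Laurent series $\theta=\sum_{\chi\in\Z^g}\theta_\chi u^{\chi}$, convergent on $T^{\an}$, with
$$\theta(q^\lambda u)=(q^{\lambda}u^2)^{-m\psi\lambda}\,\theta(u).$$
The series $\phi_j(u^n)$, which represent the $\phi_j\circ[n]$, satisfy this equation with $m=n^2$. Put
$$\fq(r)=\langle\psi r,Qr\rangle,\qquad r_\chi=-\frac{\psi^{-1}\chi}{2m},\qquad
w_\chi=\ord_t\theta_\chi-m\fq(r_\chi).$$
By the functional equation, $w_\chi$ depends only on the class of $r_\chi$ in $\R^g/\Z^g$. The number of classes is $d_m=\dim H^0(A_F,\cL^m)$. Likewise the function $\Lambda_\theta=-\log|\theta|+m\fq(r)$ descends to $A^{\an}$. Completing the square, we find on $T^{\an}$
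\begin{equation}\label{trop}
\Lambda_\theta\geq\min_\chi\bigl(w_\chi+m\fq(r-r_\chi)\bigr),
\end{equation}
with equality at the Gauss point above each $r\in\R^g$. In particular $w_\chi\geq\inf\Lambda_\theta$ for all $\chi$.

We choose constants as follows. Let $\gamma$ bound the absolute value of the continuous function $\min_j\Lambda_{\phi_j}$ on $A^{\an}$. By the theorem of Silverman and Tate \cite[Theorem A]{Si}, the Weil height $h(\phi(P))$ and the N\'eron--Tate height differ by $O(1+h(c))$. So we may also assume that
\begin{equation}\label{ST}
h(\phi(P))\leq\gamma(1+h(c))\quad\text{for all torsion points }P .
\end{equation}
Measure distances on $\R^g/\Z^g$ by $\fq^{1/2}$. The compact set $r(A^{\an}\setminus W)$ is at distance at least $2\eta$ from $\rho_0$, for some $\eta>0$. Call a class $r_\chi$ \emph{inner} if it is within $\eta$ of $\rho_0$, and \emph{outer} otherwise. There is $\tau<1$ such that, for all large $m$, at most $\tau d_m$ classes are outer. Put $b=2\gamma+2$, and choose positive integers $a$ and then $n$ with
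$$\tau(a+b+4\gamma)<a,\qquad n^2\eta^2\geq a+b+4\gamma .$$

Let $D$ be a large integer and $m=D(1+n^2)$. As $(\phi,\phi\circ[n])$ is a closed embedding, $H^0(A_F,\cL^m)$ has a basis of monomials of bidegree $(D,D)$ in $\phi$ and $\phi\circ[n]$. Consider their linear combinations $\theta$ with coefficients in $H^0(\overline C,\cO(aD\cdot o))$. They form a $k$-vector space of dimension $(aD-O(1))d_m$. Define a continuous function on $A^{\hyb}$ by
$$\|\theta\|=\frac{|\theta|}{\max_j|\phi_j|^D\,\max_j|\phi_j\circ[n]|^D}.$$
On $A^{\an}$ we have $\log\|\theta\|\leq aD$, and $\Lambda_\theta$ differs from $-\log\|\theta\|$ by at most $2\gamma D$. Hence $w_\chi\geq-(a+2\gamma)D$ for all $\chi$.

We require that $w_\chi\geq(b+2\gamma)D$ for every outer class. For one class this is the vanishing of at most $(a+b+4\gamma)D+1$ coefficients of $\theta_\chi\in k((t))$. By the choice of $a$, for large $D$ there are fewer conditions than unknowns. Fix such a $D$ and a solution $\theta\neq0$. On $A^{\an}\setminus W$, all terms in \eqref{trop} are at least $(b+2\gamma)D$: the outer ones by construction, the inner ones by the choice of $n$. So $\log\|\theta\|\leq-bD$ there.

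Let $A^\circ=\{\theta\neq0\}$, and let $\|\theta(P)\|_v$ be the above quotient formed with $|\cdot|_v$. If $\varphi\in H^0(\overline C,\cO(aD\cdot o))$, then $\varphi$ is integral over $k[f]$ and $\varphi^{m_0}/f^{aD}$ is integral over $k[1/f]$. Therefore at every place
$$\log\|\theta(P)\|_v\leq aD\,\ell_v(c)+O_v(1).$$
Apply Lemma~\ref{transfer} to $W\cup\{\log\|\theta\|<-(b-1)D\}$. We find that, unless $(P,v)\in W$,
$$\log\|\theta(P)\|_v\leq-(b-1)D\,\ell_v(c)+O_v(1).$$
Finally let $P\in A^\circ(\Qb)$ be torsion. The product formula and \eqref{ST}, applied to $P$ and $nP$, give
$$\sum_v\log\|\theta(P)\|_v=-D\bigl(h(\phi(P))+h(\phi(nP))\bigr)\geq-2\gamma D(1+h(c)).$$
If $\Sigma$ is the sum in the statement, we get
$$-2\gamma\, h(c)\leq a\Sigma-(b-1)(h(c)-\Sigma)+O(1),$$
\ie $h(c)\leq(a+b-1)\Sigma+O(1)$.
\end{proof}

\begin{thm}\label{galois}
Let $X\subsetneq\An$ be generating and defined over $k$. There is a dense open set $X^\circ\subseteq X$ such that every torsion point $x\in X^\circ(\Qb)$, of order $N$ and degree $d=[k(x):\Q]$, satisfies
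$$h(c)\ll(d\log 2N)^{g+2}\qquad\text{and}\qquad N\ll d^{\kappa},$$
where $\kappa$ depends only on $g$.
\end{thm}
\begin{proof}
If $X$ dominates $A$, the first bound follows from \ref{upper} and \ref{lower}. Otherwise the closure $Y$ of its image is a proper generating subvariety of $A$. Since $A$ is totally degenerate, it has no isotrivial part. For such $A$, Gao and Habegger \cite[Proposition 1.3, Theorem 1.4]{GH1} prove that $h(c)\ll1+\hat h(P)$ on a dense open subset of $Y$, unless the geometric generic fibre of $Y$ is a union of torsion cosets. That is excluded here, and so $h(c)\ll1$.

By \cite[Th\'eor\`eme 1.2]{GR}, the number of rational torsion points of a $g$-dimensional abelian variety over a field of degree $d$ is $\ll(d\max(1,h_{\rm Fal}))^{\kappa_0}$, with constants depending only on $g$. The point $P$ has order $N$, and the Faltings height of $A_c$ is $\ll1+h(c)$. Thus $N\ll(d\log 2N)^{(g+3)\kappa_0}$, which gives the second bound.
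\end{proof}

\section{Torsion points}

\subsection{Betti coordinates}
Along with \ref{setting} we may assume that $A$ is pulled back from a fine moduli space of principally polarized abelian varieties. We may also assume that all abelian subvarieties of the geometric generic fibre come from abelian subschemes $B\subseteq A$. The same then holds for $A_c$ whenever $c\in C(\C)\setminus C(\Qb)$. There are countably many $B$. We write $g_B$ for the relative dimension and $\pi_B:\An\to(A/B)^{\natural}$ for the projection. Each $A/B$ is totally degenerate.

Call \emph{torsion curve} a component of one of the finite \'etale $C$-schemes $\An[N]\cong A[N]$. Hindry's theorem \cite{Hi} says that, in a commutative algebraic group in characteristic zero, a subvariety with dense torsion is a torsion coset. Applied to the geometric generic fibre, it gives the following, over any algebraically closed field containing $\Qb$.

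\begin{lemma}\label{curves}
If $X\subseteq\An$ is generating and the torsion curves contained in $X$ are Zariski dense in $X$, then $X=\An$. \qed
\end{lemma}

By \cite[10.1]{De} we have $\An_c(\C)=H_1(A_c,\C)/H_1(A_c,\Z)$. A local basis of $H_1(A_c,\Z)$ thus gives a multivalued \emph{holomorphic} map $\beta:\An(\C)\to\C^{2g}$. A point is torsion exactly when $\beta$ is rational. The set of points where $\beta$ is real maps bijectively onto $A(\C)$.

Over the base $\An$, consider the 1-motive $[\Z\to A]$ sending $1$ to the image of the tautological point $x$. Its Hodge realization $\V$ is an admissible variation of mixed Hodge structures, an extension of $\Z(0)$ by $H_1(A)$. Its universal extension is $[\Z\to\An\times\G_a]$, with $1\mapsto(x,1)$. So its de Rham bundle is $\Lie\An\oplus\cO$. The period matrix, which expresses a flat basis in an algebraic one, is
\begin{equation}\label{periods}
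\begin{pmatrix}\Pi&\Pi\beta\\0&1\end{pmatrix},
\end{equation}
where $\Pi$ is the $2g\times 2g$ period matrix of $A$.

We use the Ax--Schanuel theorem for periods (\cite[Theorem 1.3]{BT}, \cf \cite[Theorem A]{BCFN}) in the following form. Take an admissible graded-polarizable integral variation on a smooth variety $Y$, with connected algebraic monodromy group $\mathbf M$. Let $\Gamma$ be an irreducible germ of analytic curve which is Zariski dense in $Y$. Then $\C(Y)$ and the entries of a period matrix, restricted to $\Gamma$, generate a field of transcendence degree at least $\dim\mathbf M+1$ over $\C$.

\begin{lemma}\label{arcs}
Let $I\subset\An(\C)$ be a real analytic arc along which $\beta$ is real, non-constant, and takes its values in an algebraic curve. Let $Y$ be the Zariski closure of $I$, and assume that $Y$ is not contained in a fibre over $C(\Qb)$. Then there is an abelian subscheme $B\neq0$ with $\dim Y\geq2g_B$, such that $\pi_B(Y)$ is a point if $Y$ lies in a fibre, and lies in a torsion curve if $Y$ dominates $C$.
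\end{lemma}
\begin{proof}
The set $Y$ is irreducible, and every subarc is Zariski dense in it. Restrict $\V$ to a smooth dense open subset of $Y$. Let $\mathbf M$ and $\mathbf M_0$ be the connected algebraic monodromy groups of $\V$ and of $H_1(A)$. The group $\mathbf M_0$ is semisimple, and the kernel $\mathbf U$ of $\mathbf M\to\mathbf M_0$ is a subspace of $H_1(A_c,\Q)$. At a very general point of $Y$, the group $\mathbf M$ is normal in the Mumford--Tate group \cite[Theorem 1]{An}. So $\mathbf U$ is a Hodge substructure. Since $c\notin C(\Qb)$ there, we get $\mathbf U=H_1(B,\Q)$ for an abelian subscheme $B$.

Let $\Gamma$ be the complexification of a small subarc. The Gauss--Manin connection is regular, so the graph of $\Pi$ over $Y$ lies in an algebraic variety of dimension $\dim Y+\dim\mathbf M_0$. The coordinates of $\beta|_\Gamma$ have transcendence degree one. By \eqref{periods} and Ax--Schanuel,
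$$\dim Y+\dim\mathbf M_0+1\geq\dim\mathbf M+1,$$
\ie $\dim Y\geq 2g_B$.

On $\V'=\V_\Q/H_1(B,\Q)$ the group $\mathbf M$ acts through $\mathbf M_0$. So, on a finite covering, the monodromy invariants of $\V'$ surject onto $\Q(0)$. They form a constant subvariation, by the theorem of the fixed part \cite[4.19]{SZ}. If $Y$ lies in a fibre, they are all of $\V'$, and so $Y\to A/B$ is constant. If $Y$ dominates $C$, then $H_1(A/B,\Q)$ has no invariants, because $A/B$ has no isotrivial part. The invariants then split the extension $\V'$, and so $Y\to A/B$ lands in a torsion curve.

Since $\beta$ is real on $I$, in both cases the same assertion holds for $\pi_B(I)\subset(A/B)^\natural$, and hence for $\pi_B(Y)$. In particular $\beta$ is constant modulo $H_1(B,\R)$ along $I$, and so $B\neq0$.
\end{proof}

\subsection{Counting}
``Definable'' refers to the o-minimal structure $\R_{\rm an,exp}$, which has analytic cell decomposition \cite{DM}.

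\begin{lemma}\label{definable}
There is a partition of $C(\C)$ into finitely many definable cells $\Delta$, each with a flat basis of $H_1(A_c,\Z)$, such that the exponential map $\exp_\Delta:[0,1]^{2g}\times\Delta\to\An(\C)$ is definable.
\end{lemma}
\begin{proof}
For the composite with $\An\to A$ this follows from the definability of the uniformization of the universal abelian variety on a fundamental set \cite{PS}. It remains to see that the set where $\beta$ is real is definable. The connection of $\V$ is regular, with quasi-unipotent local monodromy. Take a compactification of $\An$ with normal crossings. On a small sector at the boundary, the entries of \eqref{periods} are polynomials in logarithms and rational powers of the local coordinates, with holomorphic coefficients. So $\An(\C)$ is covered by finitely many definable sets, on each of which a branch of $\beta$ is definable.
\end{proof}

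\begin{propose}\label{main}
Let $X\subseteq\An$ be generating, defined over $\Qb$, with Zariski dense torsion. Then $\dim X\geq2g$.
\end{propose}
\begin{proof}
We use induction on $g$, the case $g=0$ being trivial. Suppose that $\dim X<2g$, and enlarge $k$ so that $X$ is defined over it. Call \emph{exceptional} the following countably many closed subsets of $X$, all defined over $\Qb$:
\begin{itemize}
\item the fibres $X_c$, for $c\in C(\Qb)$;
\item the sets $X\cap\ker(N\pi_B)$, for $B\neq A$ and $N\geq1$;
\item for $B\neq0$, the set of points at which the fibre of $\pi_B|_X$ has dimension at least $2g_B$.
\end{itemize}
They are proper subsets. For the first two kinds this holds because $X$ is generating. For the third, the closure of $\pi_B(X)$ has dimension at least $2g-2g_B$ by induction, so the generic fibre of $\pi_B|_X$ has dimension less than $2g_B$.

Let $I\subset X(\C)$ be an analytic arc along which $\beta$ is real, non-constant, with values in an algebraic curve. By Lemma~\ref{arcs} its Zariski closure $Y$ lies in an exceptional set; note that $B\neq A$ there, since $\dim Y<2g$.

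For each $\Delta$, consider the definable set of pairs $(b,x)\in[0,1]^{2g}\times X(\C)$ with $x\in\exp_\Delta(\{b\}\times\Delta)$. Keep only the pairs which are isolated in their fibre over $b$. By cell decomposition, the sets so obtained are the union of the graphs of finitely many continuous definable maps $\sigma_j:D_j\to X(\C)$, where $D_j\subseteq[0,1]^{2g}$. Put $\varepsilon=1/(2\kappa)$. By the theorem of Pila and Wilkie \cite[Theorem 1.10]{PW} there are \emph{definable} subsets $D_j'\subseteq D_j$ with two properties. Each point of $D_j'$ lies in a connected semi-algebraic subset of $D_j$ of positive dimension. The set $D_j\setminus D'_j$ has $O(N^\varepsilon)$ rational points of multiplicative height at most $N$.

A point $b\in D_j'$ is the origin of an injective semi-algebraic path in $D_j$. Its image under $\sigma_j$ is continuous, and analytic on a small open interval ending at the origin. This is an arc $I$ as above, and $\sigma_j(b)$ lies in its closure. So the definable set $\bigcup\sigma_j(D_j')$ is covered by exceptional sets. Decompose it into finitely many connected analytic cells. By Baire's theorem, each cell has a non-empty open part in a single exceptional set, and then lies in that set entirely. Thus finitely many exceptional sets suffice.

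By this and Lemma~\ref{curves}, there is a closed set $X'\subsetneq X$, defined over $k$, which contains $\bigcup\sigma_j(D_j')$, all torsion curves lying in $X$, and the complement of the set $X^\circ$ of \ref{galois}. Let $x\in X\setminus X'$ be a torsion point of order $N$. It is isolated in $X\cap\An[N]$, hence algebraic. Its conjugates over $k$ also lie outside $X'$ and are isolated in $X\cap\An[N]$. So each of them is of the form $\sigma_j(b)$, with $b\in(D_j\setminus D_j')\cap N^{-1}\Z^{2g}$. Therefore $[k(x):\Q]\ll N^{\varepsilon}$, and \ref{galois} gives $N\ll N^{1/2}$. So $N$ is bounded. As torsion is dense, $X$ is killed by a positive integer, and is not generating. This is a contradiction.
\end{proof}

\subsection{Conclusion}
Part (ii) of the theorem is contained in \ref{galois}. We deduce part (i) from \ref{main}.

First let $X\subseteq\An_{\C}$ be generating, with dense torsion. Let $k_1$ be an algebraically closed field of definition of $X$, of least transcendence degree. The torsion points of $X(k_1)$ are dense. If $k_1=\Qb$, then $\dim X\geq2g$ by \ref{main}. Otherwise choose an algebraically closed subfield $k_0$ over which $k_1$ has transcendence degree one. Let $Y$ be the closure of the image of $X$ in the scheme $\An_{k_0}$. It is generating, and $\dim Y\leq\dim X+1$. The points of $\An(k_0)$ lying on $X$ are not dense in $X$, since $X$ is not defined over $k_0$. So the other torsion points are dense, and each of them maps to the generic point of a torsion curve in $Y$. By Lemma~\ref{curves} we get $\dim Y=2g+1$, and again $\dim X\geq2g$.

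Now let $X\subseteq G$ be as in (i). The universal property \cite[I.1]{MM} gives a homomorphism $\varphi:\An_S\to G$ over $A_S$. It is bijective on torsion points. So some component $X_1$ of the closure of the torsion points of $\varphi^{-1}(X)$ dominates $X$. As $X$ is generating, $\varphi$ is surjective on generic fibres. Hence
\begin{equation}\label{count}
\dim X_1\leq\dim X+2g-(\dim G-\dim S).
\end{equation}
A universal vector extension has no non-zero vector quotient, so none of its proper subgroups surjects onto the abelian part. It follows that $X_1$ is generating. Let $X_2$ be the closure of its image in $\An_\C$. If $S\to C_\C$ is dominant, then $X_2$ is generating with dense torsion, and $\dim X_2\geq2g$ by the above. If $S$ maps to a point $c$, then $X_2=\An_c$ by Hindry's theorem. In both cases $\dim X_1\geq2g$, and \eqref{count} gives \eqref{rmm}. \qed

\begin{remark}\label{sharp}
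The bound $2g$ is attained. Take a hypersurface $X\subset\An$ which dominates $A$ and meets a torsion curve transversally at a smooth point $x$. Then $\beta|_X$ is a local isomorphism at $x$, and $\beta(x)$ is rational. The nearby rational values give a Zariski dense set of torsion points of $X$. Part (ii) of the theorem still applies to such an $X$.
\end{remark}

\begin{example}
Let $E\to S$ be an elliptic scheme over a complex variety. After a generically finite base change, $E$ is pulled back from the Legendre family, whose powers are totally degenerate. So \eqref{rmm} holds in every vector extension of $E^g$, however the extension class varies on $S$.
\end{example}

\begin{example}
The universal vector extension of the Jacobian of a curve is the group of differentials with simple poles and integral residues, modulo logarithmic differentials $d\varphi/\varphi$. Consider the curves of genus two
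$$y^2=x(x-c)(x-1)(x-1-c)(x-2),$$
which degenerate to a rational curve with two nodes at $c=0$. For points $(a_1,b_1)$ and $(a_2,b_2)$ on such a curve, put
$$\omega=\Bigl(\frac{b_1}{x-a_1}+\frac{b_2}{x-a_2}\Bigr)\frac{dx}{y}.$$
The residue divisor maps the three-dimensional space of parameters dominantly to the Jacobian scheme. It is therefore torsion along a Zariski dense union of curves. Nevertheless, since $3<2g=4$, the triples $(c,a_1,a_2)$ for which $\int\omega=N^{-1}\log\varphi$, for some $N\geq1$ and some rational function $\varphi$ on the curve, lie on a single algebraic surface, possibly reducible.
\end{example}

\end{document}
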